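# Fano manifolds in the deformation class of a flag variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Fano manifolds which are deformation equivalent to a rational homogeneous variety $G/P$, in all Lie types and for every Picard number. If $G$ is simple, there is at most one such manifold besides $G/P$, and we construct it whenever it exists.

## 1. Results

This paper determines all Fano manifolds which can be deformed to a flag variety. We call two Fano manifolds *equivalent* if they are joined by a chain of smooth connected families of Fano manifolds. We write $G/P_I$, where $I$ is the set of marked nodes of the Dynkin diagram $\Gamma$, numbered as in Bourbaki. Thus the Picard number is $|I|$.

In the following three cases $G/P_I$ is the bundle $Fl(J;\mathcal U)$ of flags, with dimensions in $J$, in a homogeneous bundle $\mathcal U$ on a variety $Y$. Moreover there is a surjection $s:\mathcal U\to\mathcal O_Y$, unique up to automorphisms.

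| | $\Gamma$ | $I$ | $Y$ | $\mathcal U$ | $J$ |
|---|---|---|---|---|---|
| (A) | $A_{2m-1}$, $m\ge2$ | $\{1,2\}$ | $\mathbb P^{2m-1}$ | $T(-2)$ | $\{1\}$ |
| (D) | $D_n$, $n\ge4$ | $J\cup\{n\}$ | $S_n=D_n/P_n$ | tautological | $\emptyset\ne J\subset\{1,\dots,n-2\}$ |
| (B) | $B_3$ | $\{1,3\}$ | $Q^5$ | spinor bundle | $\{1\}$ |

We put $X_I^\circ=Fl(J;\mathcal O\oplus\ker s)$. There is a fourth case (G), with $\Gamma=B_3$. Here $X^\circ_{\{2\}}$ is Pasquier's $G_2$-horospherical variety, and $X^\circ_{\{2,3\}}$ is the $\mathbb P^1$-bundle over it described in example 3.2.

**Theorem 1.1.** *Let $G$ be simple and let $X$ be a Fano manifold equivalent to $G/P_I$. Then either $X\cong G/P_I$, or the marked diagram is isomorphic to one of (A), (D), (B), (G) and $X\cong X_I^\circ$. Each $X_I^\circ$ is a non-homogeneous Fano manifold equivalent to $G/P_I$.*

**Corollary 1.2.** *For simple $G$, the component of $G/P_I$ in the moduli stack of Fano manifolds has at most two points, and $h^1(X_I^\circ,T)=1$. For semisimple $G$, the Fano manifolds equivalent to $G/P$ are the products of those equivalent to its factors.*

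We use the known case of Picard number one. Hwang and Mok [HM] proved rigidity there, with the exception of $B_3/P_2$, whose degeneration was found by Pasquier and Perrin [PP] and shown to be unique by Hwang and Li [HL].

For higher Picard number, Weber and Wiśniewski [WW] proved that $G/B$ is rigid and constructed the degeneration (A). Li proved that Fano deformations preserve products [Li1]. He also treated simply laced groups when exactly one node is unmarked [Li2], including uniqueness in (A) for $m=2$, and left undecided the case $D_4/P_{\{2,3,4\}}$, which belongs to (D) by triality. Deciding which $G/P$ degenerate is stated as an open problem in [FL]. Theorem 1.1 identifies the limits themselves.

The argument of [WW] shows that the contractions of the limit have no jumping fibers. For partial flags such fibers do occur, and we control them with the following extension of [WW, Prop. 1.2]. For a contraction $\varphi$ with general fiber $F$, the *excess* of a subvariety $\Sigma$ is $\dim\Sigma-\dim\varphi(\Sigma)-\dim F$.

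**Proposition 1.3.** *Let $\mathcal X\to\Delta$ be smooth and projective, and let $\varphi:\mathcal X\to\mathcal Y$ be a contraction over $\Delta$. Assume that for $t\ne0$ it is a fiber bundle with rational homogeneous fiber $F$, and that $H^*(X_t,\mathbb Z)\to H^*(F,\mathbb Z)$ is onto. Let $Z$ be the fiber over $y\in Y_0$, of excess $e$.*

1. *The number $e$ is the largest degree in which $H^*(Y_t)\to H^*(Z)$ is nonzero. If $\mathcal Y\to\Delta$ is smooth at $y$, then $e=0$.*
2. *If $e=0$, then $Z$ is integral, $\varphi$ is flat along $Z$, and $\mathcal Y\to\Delta$ is smooth at $y$. If also the general fiber of $\varphi_0$ is $F$, then $\varphi$ is an $F$-bundle near $Z$.*
3. *An irreducible $\Sigma\subset X_0$ of codimension $k$ has excess at most $k$. If equality holds, then $[\Sigma]=\varphi^*\beta$ with $\beta$ primitive for every ample class on $Y_t$.*

### Notation

We work over $\mathbb C$. The base $\Delta$ is a germ of a smooth curve with coordinate $t$, and we freely replace it by finite covers. Cohomology is rational unless stated otherwise. We identify that of $X_0$ and $X_t$, and a class *of degree $q$* lies in $H^{2q}$. The space $\mathbb P(E)$ parametrizes lines in $E$.

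A *lattice* is a reflexive extension $E$ across $t=0$ of a vector bundle given for $t\neq0$. It is determined by its stalk at the generic point of the special fiber, which can be prescribed. We put $E_0=E/tE$.

We use two theorems on a complete covering family of rational curves of degree one on a polarized variety. The curves through a general point are smooth there, and their tangent map is finite [Ke, Thms. 3.3, 3.4]. If the curves through a general point cover the variety, its normalization is a projective space [CMS].

## 2. Proofs

### 2.1. Proof of theorem 1.1

Fano manifolds have unobstructed deformations and $G/P_I$ is locally rigid. So it suffices to study the special fiber of a smooth Fano family $\mathcal X\to\Delta$ which equals $G/P_I\times\Delta^*$ over $\Delta^*$.

By [Wi2] the nef cone of $X_0$ is spanned by the fundamental line bundles $L_i$, $i\in I$. Hence for $J\subset I$ the projection to $G/P_{I\setminus J}$ extends to a contraction $\varphi_J:\mathcal X\to\mathcal Y^J$. We denote its fiber for $t\neq0$ by $F_J$, and the diagram of this fiber by $\Gamma_J$. Over a general section of $\mathcal Y^J$ we get a smooth Fano degeneration $\mathcal F_J$ of $F_J$. If $\Gamma$ is connected and $|I|\ge2$, every $\mathcal F_i$ is trivial, by [HM] and lemma 2.11 below.

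An *$i$-line* is a rational curve with $L_j\cdot\ell=\delta_{ij}$. General $i$-lines of $X_0$ are free, so they avoid any given subset of codimension two. Their classes span $H_2$. Consequently:

**(C)** A rational function which is constant on the general lines of every class is constant.

Let $c$ be a connected component of $\Gamma\setminus I$. A *model* of $c$ is an extension of $G/P_{I\cup c}\to G/P_I$ to a flag bundle over the generic point of $X_0$. It extends uniquely off a subset of codimension two in $X_0$ [CS, Thm. 6.13]. In type $A$ it is given by a lattice.

A model is *adapted to $i$* if its restriction to $\mathcal F_i$ is the constant family. If $c$ is not adjacent to $i$, it suffices that the model be trivial on a general $i$-line. If $c$ is adjacent to $i$, an adapted model is unique, and we denote it by $E^i$. It exists automatically when $\operatorname{Aut}F_i$ has diagram $\Gamma_i$. For our purposes the only other fibers are $C_m/P_1$ and $B_m/P_m$.

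The proof rests on two statements. The first plays the role of the reduction theorem in [Li2].

**Proposition 2.1.** *If every component has a model adapted to all marked nodes, then $\mathcal X$ is trivial.*

In cases (A), (D), (B) we call a family *standard* if it is $Fl(J;\mathcal E)$, where $\mathcal E$ is the kernel of a surjection $\mathcal U\to\mathcal O/t^u$ on $Y\times\Delta$, with $u\ge1$. Its special fiber is $X_I^\circ$, see example 3.1.

**Theorem 2.2.** *Let $\Gamma$ be connected, $|I|=2$, and $\mathcal X$ nontrivial. Then $\mathcal X$ is a standard family, or $\Gamma=B_3$ and $X_0\cong X^\circ_{\{2,3\}}$ with $I=\{2,3\}$.*

*Proof of theorem 1.1.* The varieties $X_I^\circ$ are treated in section 3, so we may assume that $|I|\ge3$ and $\mathcal X$ is nontrivial. By uniqueness of adapted models:

$(*)$ If $c$ is adjacent to $i$ and $l$, and $\mathcal F_{il}$, $\mathcal F_{jl}$ are trivial, then $E^i=E^l$ is adapted to $j$.

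Similarly, if all $\mathcal F_{ij}$ were trivial, proposition 2.1 would apply. So some $\mathcal F_{ij}$ is nontrivial. Its diagram is connected by [Li1], and it appears in theorem 2.2.

Suppose it has type $(B_3,\{2,3\})$. If $\Gamma=B_n$, take the marked node $l$ adjacent to $\Gamma_{ij}$. Then $(*)$ and proposition 2.1 make $\mathcal F_{ij}$ trivial. The case $\Gamma=F_4$ is excluded by lemma 2.15. Thus $\mathcal F_{ij}$ is standard. Let $j$ be the node defining its base $Y$.

*Step 1: a primitive class.* On $\mathcal F_{ij}$ let $U\subset\mathcal E$ be the tautological bundle, $E=\mathcal E/U$, and $\kappa\subset\mathcal E_0$ the trivial line subbundle. The loci $\{U\supset\kappa\}$ sweep out a subvariety $\Sigma\subset X_0$ of codimension $k=\operatorname{rk}E$. Its excess for $\varphi_j$ is $k$. So $[\Sigma]=\varphi_j^*\beta$, with $\beta$ primitive for all ample classes.

Let $\beta_0$ be the restriction of $\beta$ to a fiber $Y'$ of $Y^j_t\to Y^{ij}_t$. It is primitive and restricts to $c_k(E)$ on $F_i$. These properties determine it:

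- In (A), $Y'=Gr(2,2m)$ and $\beta_0=x_1^k+x_1^{k-2}x_2^2+\dots+x_2^k$ in the Chern roots, with $k=2m-2$.
- In (D) and (B), $Y'$ is an orthogonal Grassmannian, and $\beta_0=c_k(E)$ is the Euler class of $U^\perp/U$. Indeed, the kernel of restriction to $F_i$ in degree $k$ is spanned by one Schubert class, which is not primitive.

Let $l$ be a third marked node. The preimage in $Y_t^j$ of an $l$-line of $Y_t^{ij}$ has cohomology $H^*(Y')\oplus\epsilon H^*(Y')$. Here $\epsilon$ is the fiber class, and the first summand consists of polynomials in the roots of $\Gamma_{ij}$. Write $\beta=\beta_0+\epsilon\beta_1$ there.

The class of the $l$-line is a polynomial in divisors, so primitivity gives $\beta_1H^{\dim Y'-2k+2}=0$. By hard Lefschetz, $\beta_1=0$. Thus the formulas above define an *integral* class when the Chern roots are read as weights of $\Gamma_{ij}$. Such a weight $x$ becomes integral after subtracting $\langle x,\alpha_l^\vee\rangle\epsilon$.

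*Step 2: the diagram.* Suppose $l$ is attached to a spin node in (D), or to either end of the diagram in (B). Then the weights of $E$ are half-integral. So $\beta=c_k(E')-\frac\epsilon2c_{k-1}(E')$ for a vector bundle $E'$ extending $E$. This is not integral, because $c_{k-1}(E)|_{F_i}$ is a Schubert class.

In (A) let $l$ be attached to the node $b$, and put $\mu=-\langle\alpha_b,\alpha_l^\vee\rangle$. On the $F_i$-bundle over an $l$-line we have $x_1^2=0$ and $\beta=x_2^k$. Integrality gives $2m\mid2\mu b$. There are three possibilities.

- $m=2$ and only the middle node has an attachment. Then $\Gamma$ has type $D$, and we regard $A_3$ as $D_3$.
- $\Gamma=E_6$ and $I=\{1,2,3\}$, up to symmetry. This contradicts $(*)$ with $l=2$.
- $\Gamma=B_4$, with $Y_t^j=B_4/P_{\{2,4\}}$ a $Q^4$-bundle over $S_5$.

In the last case let $z_1,z_2,z_3$ be the coordinates of $D_3$, and let $\epsilon$ be the hyperplane class of $S_5$. Then $\beta=\pm z_2z_3+a\epsilon^2$. The class $z_1z_2z_3$ is a nonzero multiple of the difference of the two Schubert classes of codimension three on $S_5$, which have degrees $7$ and $5$. Primitivity gives $\beta z_1^4\epsilon^8=0$, so $a=0$. But then $\beta z_1^5\epsilon^7\ne0$, contradicting primitivity.

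We conclude that $\Gamma=D_n$, $j=n$, $J=I\setminus\{n\}\subset\{1,\dots,n-2\}$, and $i=\max J$.

*Step 3: the family.* On the $F_i$-bundle over a general $l$-line of $X_0$, the class of $\Sigma$ is $c_k(E\otimes\kappa^{-1})$. It also equals $c_k(E)$. So $\kappa$ has degree zero on lines of all classes.

By step 2, a pair inside $J$ could be nontrivial only for $\Gamma=D_4$ and $J=\{1,2\}$. In that case $E$ is an extension of trivial line bundles on a general $1$-line, so it is adapted to $1$. Hence $\mathcal F_J$ is trivial in all cases.

Let $\mathcal E$ now be the rank $n$ lattice on $\mathcal Y^J$ defined by $\varphi_J$, and let $b$ be the element of $J$ preceding $i$. The standard families $\mathcal F_{ij}$ give an overlattice of $\mathcal E/U_b$ with cyclic quotient, inducing models adapted to $j$. All graded pieces of this quotient embed in $\kappa$, and the top piece embeds in all others. The square of the top piece has a nonzero section, namely the norm of the non-isotropic vector $s$. So all pieces have degree zero. By lemma 2.13, $\mathcal X$ is standard. ∎

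*Proof of corollary 1.2.* The assertion on products follows from [Li1]. In the cases of the list, the pluri-anticanonically embedded members of the class form a smooth open subset of a Hilbert scheme, consisting of two orbits. The open orbit has reductive stabilizer, so it is affine. Hence the other orbit has codimension one, and this codimension is $h^1(X_I^\circ,T)$. ∎

### 2.2. A lemma on complete flags

The following argument is in the spirit of Langton's semistable reduction [La].

**Lemma 2.3.** *Let $\widetilde{\mathcal X}\to\Delta$ be smooth, not necessarily proper, equal to $G/B\times\Delta^*$ over $\Delta^*$, with irreducible special fiber. Assume that for every node $k$ the special fiber is covered by complete $k$-lines, and that (C) holds. Then, after a base change and a change of trivialization, the map $\widetilde{\mathcal X}\dashrightarrow G/B\times\Delta$ is birational on special fibers.*

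*Proof.* Let $\rho:\widetilde X_0\dashrightarrow G/B$ be the induced map. Since $L_l-\rho^*L_l$ is effective for all $l$, a general $k$-line is either contracted or mapped onto a $k$-line. If no class is contracted, the closure of the image is saturated for all $\mathbb P^1$-fibrations, so it is $G/B$ and we are done.

Suppose the $k$-lines are contracted. By (C) the map to $G/P_k$ is constant. Use the chart $N^-\times P_k/B$ around this fiber, with the torus action which scales the root coordinates of $N^-$ by positive weights.

For a point $y\in N^-(\mathbb C((t)))$ let $w(y)$ be the minimum of (order along $\widetilde X_0$)/(weight), taken over the coordinates of $y^{-1}\rho$. Translate by $y^{-1}$ and scale by $t^{-w(y)}$. The map stays regular at the generic point of $\widetilde X_0$, and the order of its Jacobian drops by $w(y)$ times the sum of the weights. So $w$ is bounded. Its values have bounded denominators, so it attains a maximum, and we may take the maximizing $y$ polynomial in $t$.

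For this $y$ the new map to $N^-$ is nonconstant, since a constant value could be absorbed into $y$ and would increase $w$. The map to $P_k/B$ is unchanged. Thus the $k$-lines are no longer contracted, and no new class is contracted. We conclude by repeating the step. ∎

*Proof of proposition 2.1.* The fiber product of the models satisfies the assumptions of lemma 2.3. So $\mathcal X$ is isomorphic to $G/P_I\times\Delta$ in codimension one. Both families are anticanonically polarized, hence isomorphic. ∎

### 2.3. Proof of proposition 1.3

(1) Let $M$ be the intersection of $Y_t$ with a small ball around $y$, for $|t|$ much smaller than the radius. Ehresmann's theorem for manifolds with boundary shows that $\varphi^{-1}(M)$ is homotopy equivalent to $Z$. By Leray–Hirsch,
$$H^*(Z,\mathbb Z)\cong H^*(M,\mathbb Z)\otimes H^*(F,\mathbb Z).$$
So $H^q(M,\mathbb Z)=0$ for $q>2e$. The top power of an ample class is nonzero on $Z$, so $H^{2e}(Y_t)\to H^{2e}(M)$ is nonzero. If $\mathcal Y$ is smooth over $\Delta$ at $y$, then $M$ is a ball.

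(2) If $e=0$, then $H^*(Z,\mathbb Z)\cong H^*(F,\mathbb Z)$. So $Z$ is irreducible and is the limit of nearby fibers with multiplicity one. A transversal slice at a general point of $Z$ maps finitely and with degree one onto the normal germ $(\mathcal Y,y)$, hence isomorphically. This gives smoothness, flatness and integrality.

Locally we now get a map from $\mathcal Y$ to the closure of the orbit of $F$ in a Hilbert scheme. That orbit is affine. So the locus where the fiber is not $F$ has pure codimension one in $\mathcal Y$. If it is a proper subset of $Y_0$, it is empty.

(3) We use hard Lefschetz as in [Wi1]. Let $N=\dim Y_t$, let $H$ be ample on $\mathcal Y$, and let $e'$ be the excess of $\Sigma$. The Leray–Hirsch coefficients of $[\Sigma]\neq0$ have degrees $q\le k$ and are annihilated by $H^{N-k-e'+1}$. A nonzero coefficient therefore satisfies $2q\ge k+e'$. Both assertions follow. ∎

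We return to flag varieties. Let $\Xi_i\subset X_0$ be the union of the fibers of $\varphi_i$ of positive excess. Such a fiber has excess $e\ge2$, and $e$ is a degree in which $H^*(Y^i_t)/(H^2)$ is nonzero. By (3), the codimension of $\Xi_i$ is at least the smallest such degree.

**Corollary 2.4.** *Let $\Sigma$ be a component of $\Xi_i$ of minimal codimension $k$. Then $[\Sigma]=\varphi_i^*\beta$, and $\beta$ takes both signs on the Schubert varieties of dimension $k$.*

*Proof.* If $\deg\gamma<\dim F_i$, the class $\varphi_i^*\varphi_{i*}([\Sigma]\gamma)$ has degree less than $k$. It vanishes on cycles disjoint from $\Xi_i$, hence it is zero. So $[\Sigma]=\varphi_i^*\beta$. Since $\Sigma$ has positive excess, $\beta H^{N-k}=0$. Finally, $H^{N-k}$ is a strictly positive combination of Schubert classes. ∎

**Lemma 2.5.** *Let $I=\{i,j\}$ and let $\Sigma\subset X_0$ be generically finite over $Y_0^j$. Suppose that over the image of a general $i$-line it consists of $i$-lines. Then $\varphi_i(\Sigma)$ is finite, and $\dim Y^j_0-\dim F_i\le\dim F_j$.*

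*Proof.* The correspondence $\Sigma$ gives a rational map from $X_0$, through $Y^j_0$, to a symmetric power of $Y^i_0$. It is constant by (C). Now apply proposition 1.3(3). ∎

### 2.4. Lines in jumping fibers

For a family of lines with universal curve $\pi$ we write $\hat\alpha=\pi_*\mathrm{ev}^*\alpha$. The next proof applies the associativity relation of quantum cohomology [KM] to a family of lines of excessive dimension.

**Lemma 2.6.** *Let $F=F_i$ be a Grassmannian, a quadric, a spinor variety, $E_6/P_1$ or $E_7/P_7$, of index $\iota$. Let $\delta\in\{0,1\}$. Suppose an irreducible complete family of $i$-lines in $X_0$ has dimension $\dim X_0+\iota-3-\delta$ and sweeps out $\Sigma$ of codimension $k>\delta$.*

1. *If $F$ is not an odd-dimensional quadric, then $\iota\le k+\delta$.*
2. *Let $\delta=0$, and let $F$ be a projective space of dimension $\ge2$ or a quadric of dimension $\ge 3$. Let $C_x$ be the cone of lines of the family through a general $x\in\Sigma$. Then $\int_{C_x}fL_i^{\dim C_x-2}=0$ for all $f\in H^4(Y^i_t)$.*

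*Proof.* Let $Z'$ be a component of a general fiber of $\Sigma\to\varphi_i(\Sigma)$, of dimension $n=\dim F+e'$. Let $e$ be the excess of the whole fiber of $\varphi_i$. Proposition 1.3(3) gives $2e\le k+e'$, so $e'\le e\le k$.

Put $\rho=\iota+k-\delta$ and $L=L_i$. Our lines in $Z'$ form a family $\mathcal T$ of dimension $n+\rho-3$. By bend and break, pairs of points on them give a nonzero effective cycle $\mathcal C\subset Z'\times Z'$ of dimension $n+\rho-1$.

Let $R=H^{\rm even}(Z')$ and $\langle\alpha,\beta,\gamma\rangle=\int_{\mathcal T}\hat\alpha\hat\beta\hat\gamma$. On $\widetilde R=R\oplus R^\vee$, with $R^\vee$ an ideal of square zero, put
$$\alpha*\beta=\alpha\beta+\langle\alpha,\beta,\cdot\,\rangle.$$
Write $\mathrm{ev}^*\alpha=\bar\alpha-\frac12\hat\alpha K_\pi$. Then $\widehat{\alpha\beta}=\hat\alpha\bar\beta+\bar\alpha\hat\beta$. Hence $\langle\alpha\beta,\gamma,\gamma'\rangle+\langle\alpha,\beta,\gamma\gamma'\rangle$ is symmetric in its four arguments, and $*$ is associative.

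We grade $\widetilde R$ by giving the dual of $R^q$ the degree $n+\rho-q\ge\rho$. The $R^\vee$-component of $\alpha*L^{*N}$ takes on $\gamma$ the value
$$\sum_{a+b=N-1}\int_{\mathcal C}\alpha L^a\otimes\gamma L^b.\tag{2.1}$$
In particular $L^{*(n+\rho)}\ne0$.

Write $F=G'/P'$ with $G'=\operatorname{Aut}^0F$. The Coxeter number $h$ of $G'$ is $\iota$, or $\iota+1$ for an odd quadric. In both parts of the lemma $h<\rho$; in (2) we use that $\Sigma\subset\Xi_i$ has codimension at least two.

The polynomial ring $H^*(BP')$ is generated in degrees at most $h$. So its characteristic homomorphism to $R$ lifts uniquely to $\widetilde R$. It is a free module over $H^*(BG')$, with generators in degrees at most $\dim F$. Let $\mathfrak a$ be its ideal generated by the elements of $H^*(BG')$ of degree greater than $e$. By proposition 1.3(1), $\mathfrak a$ maps into $R^\vee$. Thus its elements of degree less than $\rho$ map to zero.

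(1) Since $n+\rho>\dim F+e$, we have $L^{n+\rho}\in\mathfrak a$. So some generator of $\mathfrak a$ has degree at least $\rho$. But $\mathfrak a$ is generated by basic invariants, of degree at most $h$, and by monomials in them of degree at most $2e$. Hence $\rho\le2e\le2k$.

(2) Adjoin $f$ as a further variable of degree two to both polynomial rings. Consider a monomial $\mu$ in $f$ and the basic invariants which is minimal among those divisible by $f$ and of degree greater than $e$. Its degree is at most $e+h$. Either $\deg\mu<\rho$, or $e<\deg(\mu/f)<\rho$, because $\iota\ge3$ and $h\le\iota+1$. In both cases $\mu$ maps to zero. Therefore $f*L^{*N}=0$ for $N\ge\dim F+e-1$.

The cone $C_x$ has dimension $\rho-1$, and $n\le\dim F+k\le\rho$. If $n=\rho-1$, then (2.1) with $\alpha=f$, $\gamma=1$ gives the claim. If $n=\rho$, put $u=\int_{C_x}fL^{n-3}$ and $v=\int_{Z'}fL^{n-2}$. Taking $\gamma=1$ and $\gamma=f$ gives
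$$u\deg Z'+v\deg C_x=0,\qquad 2uv=0.$$
So $u=0$. ∎

Let $\mathcal M_i\to\mathcal X$ be the normalized closure of the family of pointed $i$-lines of the fibers $X_t$, $t\ne0$. The class $\psi=\widehat{L_i^2}$ is nef, and ample over $\mathcal X$.

**Lemma 2.7.** *For $F_i$ as in lemma 2.6(2), we have $\hat f=0$ on every curve of $\mathcal M_i$, for all $f\in H^4(Y_t^i)$.*

*Proof.* The class $\hat f$ vanishes for $t\ne0$. So on a resolution it is the class of a $\mathbb Q$-divisor $D$ supported in the special fiber. We normalize $D$ so that the component of general lines has coefficient zero. If $D\neq0$, the negativity lemma shows that $D$ involves a divisor of $\mathcal M_i$ itself.

Among such divisors choose one whose image $\Sigma\subset X_0$ has maximal dimension. Cut by $\dim\Sigma$ general hyperplanes from $\mathcal X$, and then down to a surface by general divisors relatively proportional to $\psi$. On this surface $D$ is a nonzero contractible divisor, so $D^2<0$. Thus $\int_K\hat f\psi^{\dim K-1}\ne0$ for the family $K$ of lines, in some component of $D$, through a general point of its image. This integral is the one which vanishes by lemma 2.6(2). ∎

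### 2.5. Generalities on lines

From now on $I=\{i,j\}$, except in lemmas 2.11, 2.13 and 2.15. Let $i'$ be the neighbour of $i$ in $\Gamma_j$.

Assume $\mathcal F_j$ is trivial, and let $\ell\not\subset\Xi_j$ be a limit of $i$-lines $\ell_t$. The $F_j$-bundle induced on this family $\mathbb P^1\times\Delta$ extends over the finitely many points of $\Xi_j$. The divisor $L_j$ is nef on the extension, because a multiple of it is generated outside finitely many fibers. So the tautological section, which has $L_j$-degree zero, extends without breaking. Let $T_j|_\ell$ be the vertical tangent bundle along it.

**Lemma 2.8.**

1. *All summands of $T_j|_\ell$ have degree $\le0$. The sections of $L_j$-degree zero form a product $\Phi\times\ell$. Here $\Phi\subset F_j$ is the homogeneous subvariety of a subdiagram, and $T\Phi$ is the trivial part of $T_j|_\ell$.*
2. *Suppose the $\ell_t$ are images of $i$-lines of $G/B$, as is automatic for $\alpha_i$ long. If $i'\ne j$ is an end node of the diagram of $\operatorname{Aut}F_j$, then the bundle has the same splitting type on $\ell$ as on $\ell_t$.*

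*Proof.* Part (1) follows from Grothendieck's splitting theorem and nefness of $L_j$.

In (2) the type on $\ell_t$ is a multiple $\lambda$ of $\omega_{i'}^\vee$. The type on $\ell$ is a dominant coweight
$$\lambda+\nu,\qquad\nu=\sum m_k\alpha_k^\vee,\quad m_k\in\mathbb Z_{\ge0},\quad m_j=0,\tag{2.2}$$
where the last condition expresses (1). If $m_k=0$ and $k\ne i'$, dominance forces $m$ to vanish at all neighbours of $k$. Hence $\nu=0$. ∎

**Lemma 2.9.** *Let $P\subset F_j$ be a general translate of a subvariety. Suppose that for a general $i$-line meeting $P$, the intersection $\Phi\cap P$ has larger dimension on $X_0$ than on $X_t$. Then there is a family as in lemma 2.6 with $\delta=0$ and $1\le k\le\dim P$.*

*Proof.* The images in $\mathcal Y^j$ of the lines meeting $P$ have a flat limit of the same dimension. By assumption, the general lines of $X_0$ do not fill this limit. So the special fiber of $\mathcal M_i$ has another component whose image meets $P$. Since $P$ is general, this image has codimension at most $\dim P$. ∎

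The next lemma is a relative version of the induction of Hwang and Mok through the lines at a general point.

**Lemma 2.10.** *Let $\alpha_i$ be long and let $i'$ be as in lemma 2.8(2). Then the preimage $\mathcal K\subset\mathcal M_i$ of $\mathcal F_j$ is smooth over $\Delta$.*

*Proof.* Let $(\ell,x)\in\mathcal K_0$, and let $T^-$ be the negative quotient of $TX_0|_\ell$. Generic smoothness, applied to the strata of the space of pointed lines, shows that $H^0(\ell,TX_0)\to T_{\varphi_j(x)}Y^j_0$ is onto. So $T_j|_\ell\to T^-$ is onto at $x$.

By lemma 2.8, $T_j|_\ell$ has degrees $0$ and $-1$. Hence $T^-$ is a sum of copies of $\mathcal O(-1)$, and $H^1(\ell,TX_0)=0$. So the space of pointed lines is smooth at $(\ell,x)$ and submersive over $\mathcal Y^j$. ∎

**Lemma 2.11.** *If $\Gamma$ is connected, $|I|\ge2$ and $F_i=B_3/P_2$, then $\mathcal F_i$ is trivial.*

*Proof.* Passing to some $\mathcal F_{ij}$, we reduce to $(B_n,\{n-3,n-1\})$ or $(F_4,\{2,4\})$. Lemma 2.10 applies. For $t\ne0$ the map $\mathcal K_t\to F_j$ is a $\mathbb P^1\times\mathbb P^1$-bundle, with $\psi=\eta+2\zeta$ on the fibers, where $\eta,\zeta$ are the two rulings.

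By proposition 1.3 all fibers of $\mathcal K_0\to F_j$ are integral surfaces. On each of them $h^0(\zeta)\ge2$, $\zeta^2=0$ and $\psi\zeta=1$. So $|\zeta|$ is a free pencil of integral curves of arithmetic genus zero. Since $\psi$ is ample, the fiber is $\mathbb F_0$ or $\mathbb F_2$.

If $\mathcal F_i$ is nontrivial, the general fiber is $\mathbb F_2$ by [HL], hence all fibers are. Restrict to a line in $F_j$, with fiber class $\epsilon$. Normalize $\eta,\zeta$ to have square zero. Exactly one of them is integral, since for $t\ne0$ we get $\mathbb F_0\times_{\mathbb P^1}\mathbb F_1$. The negative sections form a smooth ruled surface $S\equiv\eta-\zeta+a\epsilon$, so $a\notin\mathbb Z$. But adjunction gives
$$0=K_{S/\mathbb P^1}^2=(-\eta-3\zeta+a\epsilon)^2(\eta-\zeta+a\epsilon)=2a.\qquad∎$$

### 2.6. Recognition of the standard families

**Lemma 2.12.** *In case (A) or (B), suppose that in every nontrivial family the fibration of $X_0$ which specializes $G/P_I\to Y$ has a rational section contracted to a point by the other contraction. Then every nontrivial family is standard.*

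*Proof.* The ring $H^*(Y)$ is generated by $H^2$. By proposition 1.3 and [HM], $\mathcal X=\mathbb P(\mathcal E)$ for a vector bundle $\mathcal E\subset\mathcal U$ on $Y\times\Delta$ with nef dual. The section is finite over $Y$, so it gives a subbundle $\mathcal O\subset\mathcal E_0$.

Enlarge $\mathcal E$ by the elementary modification along this subbundle. The new bundle again has nef dual, so it defines a Fano family. It still lies in $\mathcal U$, as $H^0(\mathcal U)=0$. After finitely many steps we therefore reach a trivial family.

Retrace these steps. The first one takes the kernel of a surjection $s$ and has special fiber $\mathcal O\oplus\ker s$. As $c_{\rm top}(\ker s)\ne0$, any surjection $\mathcal O\oplus\ker s\to\mathcal O$ is nonzero on the first summand. By induction the total quotient is a line bundle over $\mathcal O/t^u$. It is trivial because $H^1(\mathcal O_Y)=0$. ∎

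**Lemma 2.13.** *Let $I=J\cup\{j\}$, with $\Gamma\setminus\{j\}$ connected of type $A$. Write $G/P_I=Fl(J;\mathcal U)$ over $Y=G/P_j$, the tautological subbundles being trivial on $j$-lines. Assume that they remain so on general $j$-lines of $X_0$, and that $\mathcal F_J$ is trivial, defining a lattice $\mathcal E$ on $\mathcal Y^J$.*

*Let $U$ be zero or a tautological subbundle, of corank at least three. Let $E'\supset\mathcal E/U$ be a lattice with cyclic quotient whose graded pieces have degree zero on lines of all classes.*

1. *The lattice $E'$ is induced by an overlattice $\mathcal E'\supset\mathcal E$ with cyclic quotient. General $j$-lines of $X_0$ map to free curves in $Fl(J;\mathcal E'_0)$.*
2. *Suppose $j$-lines cover the complete flag bundle of $\mathcal E_0'$. This holds if the induced models are adapted to $j$. Then $\mathcal Y^J=Y\times\Delta$ and $\mathcal E'=\mathcal U$. In case (D) the family is standard.*

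*Proof.* (1) The first graded piece is a section of $\mathcal E_0/U$. On a general $F_J$ such sections are constant, so it comes from a line $\kappa\subset\mathcal E_0$. Modify $\mathcal E$ along $\kappa$. On $F_J$ the new quotient is $\mathcal O\oplus(\mathcal E_0/\kappa)/U$. It is reflexive by the assumption on the corank, and its sections are again constant. So we can continue.

Let $U_a$ be the largest tautological subbundle. The map $\mathcal X\dashrightarrow Fl(J;\mathcal E')$ is regular along a general $j$-line. On the special fiber the cokernel of its differential is $U_a^*\otimes\kappa$, which is trivial on that line. This gives freeness.

(2) If the models are adapted, the same computation applies to the complete flag bundles and gives the covering. Lemma 2.3 then identifies $(\mathcal Y^J,\mathcal E')$ with $(Y\times\Delta,\mathcal U)$. By proposition 1.3, $\mathcal E$ is locally free and $\mathcal X=Fl(J;\mathcal E)$.

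The sheaf $Q=\mathcal U/\mathcal E$ is Cohen–Macaulay. Its top graded piece gives a nonzero map $s:\mathcal U\to\mathcal O_Y$. Off the zero locus of $s$, the sheaf $Q$ is a line bundle over $\mathcal O/t^u$. In case (D) this zero locus is empty or has codimension $n-1\ge3$. So $H^1(\mathcal O)$ vanishes on its complement, and $Q\cong\mathcal O/t^u$ there. By depth, this holds everywhere. ∎

### 2.7. Proof of theorem 2.2: adjacent nodes

If $\Gamma=I$, proposition 2.1 applies directly. Otherwise we first make the following observation.

$(**)$ *Let $F_i$ be as in lemma 2.6(2). If an $i$-line $\ell$ misses $\Xi_i\cup\Xi_j$, then $T_j|_\ell$ has no trivial summand.*

Otherwise lemma 2.8 gives a surface $S=\gamma\times\ell$, with $\gamma$ a $j$-line. It is orthogonal to $\varphi_j^*H^4$, because it lies over a curve where $\varphi_j$ is smooth. It is orthogonal to $\varphi_i^*H^4$ by lemma 2.7. For adjacent nodes every Schubert class of degree two lies in one of these two spaces. So $[S]=0$, which is absurd.

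Now let $F_i=\mathbb P^1$ and $\langle\alpha_i,\alpha_j^\vee\rangle=-1$. Let $v:T_i\to T_{\mathcal X/\Delta}$ be the relative tangent line bundle of $\varphi_i$. Along $F_j$, whose normal bundle is trivial, $v$ defines a rational map $\tau:F_j\dashrightarrow\mathbb P(T_yY_0^j)$ given by linear forms. By Kebekus' theorem, the components of its general fibers are the varieties $\Phi$.

**Lemma 2.14.** *Suppose $\dim\Phi>0$. If $F_j$ is a projective space and $\Phi$ is a line, then $\dim F_j$ is even. On general planes of $\Phi$, and on $\Phi$ itself if it is linear,*
$$\mathrm{ch}_{2u}(F_j)=\mathrm{ch}_{2u}(\Phi)-\frac{H^{2u}}{(2u)!}\qquad(u\ge1).\tag{2.3}$$

*Proof.* We show that the zero locus of $v$ has a twisted symplectic normal bundle, a phenomenon familiar from Ein's work on dual varieties [Ei].

Let $\mathrm{ev}:M\to X_0$ be the normalized universal family of the closure of the general $i$-lines. It is birational, and $M$ is smooth along a general product $\Phi\times\ell$. There $v=\sigma\cdot d\mathrm{ev}$ in the direction of the lines. The divisor $D=\{\sigma=0\}$ is a union of lines and cuts a hyperplane section on $\Phi$. Off $D$ the map $\mathrm{ev}$ is a local isomorphism.

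Let $\Sigma=\overline{\mathrm{ev}(D)}$ have codimension $k$. Call $x\in\Sigma$ *good* if the zero scheme of $v|_{X_0}$ is smooth of codimension $k$ at $x$.

*Step 1: smooth points of $D\cap\Phi$ are good.* At such a point the direction map $M\to\mathbb P(TX_0)$ is an immersion. Indeed, $\ker d\tau=T\Phi$, and $\mathrm{ev}$ embeds $\Phi$.

Take first a general point of $D$. Choose components $w_a=\sigma u_a$ of $v$ such that $u_1=1$ and $u_2,\dots,u_k$ are coordinates on the fiber of $D\to\Sigma$. Along that fiber $dw_a=u_a\,d\sigma$. So the $dw_a(x)$ are independent, and $x$ is good.

Over any good point, $v/\sigma$ lifts to a regular nonvanishing field on the blow-up of $\Sigma$. Its integral curves identify $M$ with this blow-up. Hence the ramification divisor of $\mathrm{ev}$ is $(k-1)D$. At any smooth point of $D\cap\Phi$ the corank of $d\mathrm{ev}$ is therefore at most $k-1$. So $\mathrm{ev}|_D$ has constant rank there, and the preceding argument applies again.

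*Step 2: the symplectic form.* Near a good point the zero scheme of $v$ on $\mathcal X$ has ideal $(w_1,\dots,w_k,t^m)$. Thus $v=\sum w_av_a+t^mv_0$ with $v_0,\dots,v_k$ independent. On the good locus we obtain subbundles $\mathcal D\subset\mathcal V\subset TX_0$, spanned by $v_1,\dots,v_k$ and by $v_0,\dots,v_k$, with
$$\mathcal D\cong N\otimes T_i,\qquad\mathcal V/\mathcal D\cong T_i,\qquad N=N_{\Sigma/X_0}.$$

The limit lines through a general $x\in\Sigma$ belong to exceptional divisors of $\mathcal M_i\to\mathcal X$ centered on $\Sigma$. So they lie in $\Sigma$ and are smooth at $x$. Their directions are the limits of $v$, and fill $\mathbb P(\mathcal V_x)$. By proposition 1.3(3), the general fibers of $\varphi_i|_\Sigma$ have dimension exactly $k+1$. They are the leaves of $\mathcal V$, and their normalization is $\mathbb P^{k+1}$ by [CMS]. In this space the lines of $D$ are those tangent to $\mathcal D$, and they form a linear complex.

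A limit of projective spaces of degree one is a projective space after normalizing the family. So the leaf through any good point $x$ is also an open part of some $\mathbb P^{k+1}$, carrying a skew form whose isotropic lines all belong to $D$.

If a point $z$ lay in the kernel of this form, the fiber of $\mathrm{ev}$ at $(\overline{xz},z)$ would have dimension $k$. But $x$ is good, so $M$ and $D$ are smooth along this line, and the corank of $d\mathrm{ev}$ is at most $k-1$. Hence the form is nondegenerate and $\mathcal D$ is a contact distribution on the leaves. It follows that $k$ is even and $N\cong N^*\otimes T_i^{-1}$.

*Step 3.* In the first assertion $\tau$ is a projection from a point, so $k=\dim F_j$.

A linear space in $\Phi$ not contained in $D$ meets $D$ transversally, hence in good points. Restrict to it the sequence
$$0\to TM\to\mathrm{ev}^*TX_0\to N/\mathcal O_D(D)\to0.$$
Up to a constant, $\mathrm{ch}(F_j)-\mathrm{ch}(\Phi)=(1-e^{-H})(\mathrm{ch}\,N-e^H)$. Since $N\cong N^*(1)$, the series $(1-e^{-H})\,\mathrm{ch}\,N$ is odd. This gives (2.3). ∎

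**Lemma 2.15.** *Let the marked diagram be $(B_n,\{n-1,n\})$ or $(C_n,\{n-1,n\})$ with $n\ge3$, or $(F_4,\{3,4\})$. Then $\mathcal X$ is trivial, or $\Gamma=B_3$ and $X_0\cong X^\circ_{\{2,3\}}$. Granted theorem 2.2, $\mathcal X$ is also trivial for $(F_4,\{2,3,4\})$.*

*Proof.* Let $i$ be the last node, so that $F_i=\mathbb P^1$. Suppose $\Xi_i\ne\emptyset$. The birational map $\mathcal M_i\to\mathcal X$ then has an exceptional divisor, with image $\Sigma$ of some codimension $k\ge2$ in $X_0$.

A $k$-dimensional family of lines in $\Sigma$ passes through its general point. So $\Sigma$ has excess $k$, its general fibers have normalization $\mathbb P^{k+1}$, and $[\Sigma]=\varphi_i^*\beta$ with $\beta$ primitive. Classes from $Y_t^i$ of degree $k+1$ vanish on this $\mathbb P^{k+1}$. Since $\alpha_i^2=4H^2$ comes from $Y_t^i$, the number $k$ is even, and all classes of odd degree from $Y_t^i$ vanish there.

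Let $U$ be the tautological bundle of the unmarked component, viewed as a topological bundle on $\mathbb P^{k+1}$. The quadratic invariant of $G$ gives $2c_2(U)=H^2$ in type $C$, which is impossible. In the other types it gives $c_2(U)=2H^2$.

If $k\ge4$, then $c_1=c_3=0$. Moreover $c_4=0$ for $F_4$, while for $B_n$ the relation $c(U)^2(1-4H^2)=1$ gives $c_4=6$. Both values violate the Riemann–Roch congruence $c_2(c_2+1)\equiv2c_4\pmod{12}$ on $\mathbb P^4$. So $k=2$.

If $I=\{i,j\}$, there are two Schubert surfaces in $Y^i_t$, so $\beta$ is nonzero on both. One is a plane of $F_j$. Then $\tau$ has a base locus of codimension two, so it is a pencil and $\Phi$ is a hyperplane section. For $F_j=Q^6$ this is impossible. For $F_j=\mathbb P^{n-1}$, formula (2.3) gives $n=3$. Then $\Sigma$ is a rational section over $Y^j_0$, and lemma 2.5 gives $5\le2$.

For $(F_4,\{2,3,4\})$ the families $\mathcal F_{24}$ and $\mathcal F_{34}$ are trivial, so $\beta$ vanishes on the two Schubert planes. The third Schubert surface is the $F_3$-bundle over a $2$-line, which can be taken general. Modulo planes of $F_2$, the fourth is the intersection of $L_2$ with the $F_2$-bundle over a general $3$-line. Thus $\beta\ge0$ on all four, contradicting primitivity.

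So $\varphi_i$ is smooth and $\mathcal Y^i$ is a smooth Fano family. It is trivial unless $\Gamma=B_3$. In that case it may instead be, after a base change, a pullback of the family in example 3.2, because the Kuranishi space of $X^\circ_{\{2\}}$ is one-dimensional [PP].

In either case compare $\mathcal X$ with the known $\mathbb P^1$-bundle $\mathcal X'$ over $\mathcal Y^i$. If $X_0\dashrightarrow X_0'$ contracted the $i$-lines, then by (C) its image would lie in a fiber of the map given by $L_i$. No such fiber dominates $Y_0^i$. So the map is birational, and $\mathcal X\cong\mathcal X'$. ∎

Three kinds of adjacent pairs remain.

**Two long roots.** Both fibers are Hermitian symmetric. For $t\ne0$, the bundle $T_j$ is a sum of copies of $\mathcal O(-1)$ on $i$-lines. If this persists on $X_0$, and likewise with $i,j$ exchanged, then proposition 2.1 applies. So assume $\dim\Phi>0$ for general $i$-lines. Then $\dim F_j\ge2$, and $F_i$ is not as in $(**)$.

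If $F_i\ne\mathbb P^1$, then $\Gamma$ has type $E$ and $\dim F_j\le4$, while $F_i$ has index at least five. This contradicts lemmas 2.9 and 2.6(1). Thus $F_i=\mathbb P^1$.

Apply (2.2) with $\lambda=\omega_j^\vee$. Dominance at $j$ shows that $\nu$ is supported on one component $c$ of $\Gamma_j\setminus\{j\}$. For the neighbour $k\in c$ of $j$ it gives $m_k=1$ and $\langle\alpha_j,\alpha_k^\vee\rangle=-1$. This excludes $F_j=Q^3$ and $LG(3,6)$.

If $\Phi$ is a line, then $c$ is the only component and $\nu-\omega_k^\vee$ is dominant for $c$. It is nonzero, since the minuscule coweight $\omega_k^\vee$ is not in the coroot lattice. So $\langle\omega_k,\omega_k^\vee\rangle<1$, which means that $F_j$ is a projective space. By lemma 2.14 we are in case (A). The base points of $\tau$ form a section, contracted by lemma 2.5. Lemma 2.12 concludes.

If $\dim\Phi\ge2$ we use (2.3). The values of $2\mathrm{ch}_2$ on planes are as follows (compare [AC]). For the Grassmannian the plane lies in $\mathbb P^a$.

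| $\mathbb P^q$ | $Gr(a,a+r)$ | $Q^m$ | $S_n$ | $E_6/P_1$ | $E_7/P_7$ |
|---|---|---|---|---|---|
| $q+1$ | $a-r+2$ | $m-2$ | $4$ | $6$ | $8$ |

The value for $\Phi$ must exceed the value for $F_j$ by one, on each family of planes of $\Phi$. Going through the subdiagrams leaves $\mathbb P^4\subset S_n$ and $\mathbb P^a\subset Gr(a,a+2)$. The first fails (2.3) for $u=2$, since $24\,\mathrm{ch}_4(S_n)=16H^4$ on $\mathbb P^4$.

In the second, $\Gamma=D_{a+2}$ and $F_j=Gr(a,\mathcal E_0)$. The quotient $\mathcal E/U$ has type $(0,-2)$ on general $i$-lines. Dually, $F_j$ is the variety of lines in $\mathbb P^{a+1}$, and $\Phi$ consists of the lines through a point. A general line contains exactly one such point, so these points form a hyperplane. Hence the trivial summand of $\mathcal E/U$ comes from a line $\kappa\subset\mathcal E_0$.

Modify $\mathcal E$ along $\kappa$ as in lemma 2.13(1), with $i,j$ exchanged. The general $i$-lines of the new model have type $(-1,-1)$ or $(0,-2)$. In the latter case we repeat. The new line $\kappa$ is complementary to the image of the old lattice, since that image gives the summand $\mathcal O(-2)$. So the total quotient stays cyclic. The length of $H^1(\ell\times\Delta,\mathcal E/U)$ drops at each step, so the process ends. By lemma 2.13(2), $\mathcal X$ is standard.

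**The diagram $(F_4,\{2,3\})$.** Both fibers are planes. By $(**)$, the model $E^3$ is adapted to $2$.

We claim that $\Xi_2$ misses the general $F_3$. Otherwise it has codimension two, and we apply corollary 2.4. The two Schubert surfaces are represented by $F_3$ and by the subbundles $\mathbb P(\mathcal O\oplus\mathcal O(-1))$ of the $F_3$-bundle over a general $2$-line. The latter move, with base locus that line, which misses $\Xi_2$. So $\beta\ge0$ on both, a contradiction.

By $(**)$, $T_2$ has type $(-2,-2)$ or $(-1,-3)$ on every line of $F_3$. If the general type were $(-1,-3)$, the bundle would be uniform, hence split [OSS], with $c_2=3$ instead of $4$. So $E^2$ is adapted to $3$, and $\mathcal X$ is trivial.

**The diagram $(C_n,\{i,i+1\})$, $j=i+1<n$.** By $(**)$ and lemma 2.14, both splitting types persist on $X_0$. Let $U'\subset U$ be the tautological bundles of ranks $i$ and $i+1$, with the lattice $U$ given by $\varphi_i$. Let $\mathcal E=U'^\perp/U'$ have the lattice given by $\varphi_j$. By proposition 2.1 it suffices to show that the symplectic form on $\mathcal E$ remains nondegenerate.

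Put $V=H^0(U^*)^*$, and consider the rational map $\rho$ from the complete flag bundle of $U_0$ to the flags in $V_0$. Its first component is linearly nondegenerate, so no component is constant. As in lemma 2.3, it maps general lines of every class onto lines.

Let $W\subset V_0$ be the span of $\rho(F_j)$. Then $W/U'$ is generically a quotient of $\mathcal E_0$. On an $i$-line, $U'^\perp/U$ has type $(0,\dots,0,-1)$. So $W$ has degree $0$ or $-1$ there.

The derivative of $W$ along $i$-lines is thus a family of maps $W\to V_0/W$ of rank at most one, bilinear in $u\in U'^*$ and $x\in\mathcal E_0$, and vanishing on $U'+x$. For fixed $u$, a linear space of such maps has a common kernel or a common image. A common kernel would be all of $W$, so they have a common image.

These images span a space $W^+\supset W$ with $\dim W^+\le\dim W+i$, which is constant along $F_j$. It is also constant along $F_i$, because $F_i$ maps to a linear subspace of the Grassmannian. By (C), $W^+=V_0$. Since $\dim W\le2n-i$, equality holds. So $\rho$ embeds $F_j$, and $W$ moves along general $i$-lines.

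Fix a general section $U_{i-1}$ over $\Delta$, and let $V'=U_{i-1}^\perp/U_{i-1}$. The linear spaces $\mathbb P(V'_t)\subset Y_t^j$ have a normalized closure which is a projective bundle over $\Delta$. It maps linearly to $\mathbb P(V')$. The image of its special fiber contains the moving hyperplanes $\mathbb P(W/U_{i-1})$, so this map is an isomorphism.

Therefore $\mathcal Y^j\dashrightarrow Gr(i,V)$ is regular along this closure. The Chern classes of $U'$ generate $H^*(Y_t^j)$, so proposition 1.3 shows that $\mathcal E$ is locally free there. But on $\mathbb P(V')$ it is the reflexive null-correlation sheaf of the form on $V'$. This sheaf is locally free only if the form is nondegenerate modulo $t$, as required.

### 2.8. Proof of theorem 2.2: non-adjacent nodes

We argue by induction on the dimension. Let $c$ be the component between $i$ and $j$. The other components have adapted models, by the dominance argument of lemma 2.8; for $(B_n,\{n-2,n\})$ we return to this point below. So it suffices to find one for $c$.

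**The main case.** Assume that lemma 2.10 applies, and that the nodes beyond $i$ form a simply laced chain, possibly empty. After choosing $i$ suitably, this covers all pairs except:

- two neighbours of an unmarked branch node;
- $(C_n,\{i,j\})$ with $i,j<n$;
- $(B_n,\{n-2,n\})$;
- $(F_4,\{1,4\})$.

For $(F_4,\{2,4\})$, the variety $\mathcal K_t$ is a complete flag variety. By the proof of lemma 2.11, the general fiber of $\mathcal K_0\to F_j$ is $\mathbb F_0$. The third class of lines has degree one for $\psi+L_j$, so it does not break. Hence lemma 2.3 applies to $\mathcal K$, and $E^i$ is adapted to $j$.

In the other cases $\mathcal K_t=\mathbb P^{a-1}\times X'$, where $X'$ has diagram $(\Gamma_j,\{i',j\})$. We check that $\mathcal K$ is a Fano family. For $a=1$, the nef classes $\psi$ and $L_j$ span the nef cone of $\mathcal K_t$. For $a>1$, lines of all three classes have degree one for the ample class $\psi+L_j$.

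Every point of $\mathcal K_0$ is joined to a fixed limit of one factor by a chain of lines of the other factor. By [Oc, Lemma 3.2], modulo these lines, every curve is a nonnegative multiple of a curve in that limit. On the limit, the classes of the other factor are numerically trivial. It follows that all fundamental classes are nef.

By [Li1], $\mathcal K=\mathbb P^{a-1}\times\mathcal X'$. If $\mathcal X'$ is trivial, then $E^i$ is adapted to $j$. Otherwise it is one of the families of theorem 2.2. Its contraction onto $F_j$ has no jumping fibers, by proposition 1.3, and $i'$ is an end node. In the list this leaves only $\Gamma_j=D_r$, with $j$ a spin node and $i'$ the first node.

So $\Gamma=D_n$, and by induction $E^i\subset E^j$ has cyclic quotient. Here $E^i=\mathcal E/U$ is the quotient bundle on $F_i=Gr(a,\mathcal E)$. On lines of both classes, the bottom graded piece of $E^j/E^i$ has degree $\le0$. The top piece has degree $\ge0$, since it is a generic quotient of the nonnegative part of $E^j$. As each piece embeds in the next, all have degree zero. By lemma 2.13, $\mathcal X$ is standard.

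**Two neighbours of the branch node.** Now $F_i=Gr(a_i,a_i+r)$ and $F_j=Gr(a_j,a_j+r)$, with $r\ge3$. Up to a twist, $E^i$ and $E^j$ are the two quotient bundles. Their splitting types on general lines are the same as on $X_t$. Otherwise lemma 2.9, with $P=\mathbb P^r$, would contradict lemma 2.6(1). We normalize them to be $(1,0,\dots,0)$ on $i$-lines and $(0,-1,\dots,-1)$ on $j$-lines.

Suppose the two models differ. Rescaling the identity gives nonzero maps $E_0^j\to E^i_0$ and $E_0^i\to E_0^j$, of ranks $p$ and $p'$, with $p+p'\le r$. By symmetry assume $p\le r-2$.

On $F_i$ the saturated image $K\subset E^i_0$ has degree zero. Indeed it is a proper subsheaf of the stable quotient bundle, and generically a quotient of a bundle which is nef on general lines. Its determinant is an element of $\Lambda^p\mathcal E_0$ which is decomposable in every quotient of dimension $p+2$. Such an element is decomposable, by the Plücker criterion of [EM]. So $K$ comes from a subspace of $\mathcal E_0$.

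On a general $j$-line, the trivial summand of $E^j$ maps onto that of $E^i$. So $K$ meets the trivial part $\mathcal O^{a_i+1}\subset\mathcal E$ in a constant line. The hyperplanes of $\mathcal O^{a_i+1}$ containing this line give a family of $j$-lines with $\delta=1$. It sweeps out $\Sigma=\{U\cap K\ne0\}$, of codimension $r-p+1$. Lemma 2.6(1) gives $a_j+r\le r-p+2$. Hence $a_j=p=1$.

If also $p'\le r-2$, then $a_i=p'=1$, and we get a second locus $\Sigma'$. Both loci are rational sections. By lemma 2.5 they are contracted to points by $\varphi_j$ and $\varphi_i$ respectively, and $r=3$. So their intersection is finite, hence empty by dimension. But $[\Sigma']=\varphi_i^*\beta\ne0$ and $\varphi_{i*}[\Sigma]=1$, so $[\Sigma][\Sigma']\neq0$. This is a contradiction.

Thus $p'=r-1$, and $E^j/E^i$ is cyclic. As in the main case, lemma 2.13 applies and shows that $\mathcal Y^i$ is trivial.

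Consider a general point $U_{a_i-1}+K$ of $\Sigma$. The lines of $\Sigma$ through it have directions in $\Lambda^2\mathbb C^{r+1}\subset T_yY$, where $\mathbb C^{r+1}=\mathcal U_y/U_{a_i-1}$. They include all $w\wedge w'$ with $w$ in a hyperplane, so they span this space. Therefore $\Sigma$ has excess at least $\binom r2$, while its codimension is $r$. So $r=3$, we are in case (D), and $\mathcal X$ is standard.

**The diagram $(C_n,\{i,j\})$, $j=i+r<n$.** Here $F_i=Gr(i,\mathcal E)$, and $T_j$ contains $(E^j)^*\otimes W$, with $W$ symplectic and constant along $F_i$. Fix a general $w\in W$. For $t\ne0$, the spaces $(E^j)^*\otimes w$ lie in the fixed subspace $\mathcal E^*\otimes w$ of the normal space to $F_i$.

Since $(\varphi_i,\varphi_j)$ is finite, $T_j$ injects generically into this normal space also for $t=0$. Hence on $\mathcal F_i$ we have $E^j=\mathcal E'/U$ for a constant lattice $\mathcal E'\supset\mathcal E$. We may choose it so that the kernel $K$ of $\mathcal E_0\to\mathcal E_0'$ has dimension less than $r$.

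If $K\ne0$, then $E^j$ is not locally free along $\{U\cap K\ne0\}$. So $\Xi_j$ has codimension at most $r$. But all Schubert varieties of $C_n/P_i$ of dimension at most $r$ lie in $F_i$, where they can be moved. This contradicts corollary 2.4. So $E^i=E^j$.

**The diagram $(B_n,\{n-2,n\})$.** Put $i=n-2$ and $j=n$, so $F_j=\mathbb P^3$. The group $H^4(B_n/P_n)$ is spanned by $H^2$, so $\Xi_i\cap F_j$ is finite. Off this set, $\mathbb P(E^i)|_{\mathcal F_j}$ is a degeneration of $C_2/B$. A general point of its special fiber determines a line $\lambda\subset F_j$, the limit of the $j$-lines through it.

If $\lambda$ misses $\Xi_i$, then lemma 2.8 shows that it lifts to a $j$-line, and that the model of the other component is trivial on it. So lemma 2.3 applies, the models are adapted to $j$, and $\mathcal X$ is trivial.

Otherwise all the lines $\lambda$ pass through one point of $\Xi_i\cap F_j$. These points form a rational section $\Sigma$ of $\varphi_j$. For a general $i$-line $\ell$ we have $\lambda\subset\Phi$, and the ruling of $\lambda\times\ell$ through that point lies in $\Sigma$. Lemma 2.5 gives $\binom i2+3i\le3$, so $n=3$. By lemma 2.12, $\mathcal X$ is standard.

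**The diagram $(F_4,\{1,4\})$.** Put $i=1$ and $j=4$, so $F_i=Q^5$ and $F_j=\mathbb P^5$. The ring $H^*(F_4/P_4)/(H)$ lives in degrees $0$ and $4$. Hence $\Xi_i\cap F_j$ has dimension at most one, and a component of $\Xi_i$ of codimension four has primitive class. The two Schubert classes of codimension four have degrees $33$ and $45$ [IM]. So an integral primitive class cannot take the value $1$ on $\mathbb P^4\subset F_j$. In particular *no component of $\Xi_i$ cuts $F_j$ in a line*.

Over $F_j\setminus\Xi_i$ the pointed $i$-lines form a $Q^3$-bundle, which degenerates $C_3/P_{\{1,3\}}$. A general point of it determines a plane $\Pi\subset\Phi\subset F_j$, the limit of Lagrangian planes. Along a line of $Q^3$, this plane is constant or moves in a pencil.

Suppose the general $\Pi$ meets $\Xi_i$. If the intersection contained a curve, it would be a unique line common to all $\Pi$, which is excluded. So the intersection is finite, and general lines of $\Pi$ are free in the $Q^3$-bundle. As in (C), no nonconstant rational function on $F_j$ is constant on the general $\Pi$. In particular the planes $\Pi$ cannot all meet a fixed $\mathbb P^3$ in lines.

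A point of $\Pi\cap\Xi_i$ which does not move along the pencils is therefore fixed. A point which moves describes a curve contained in the span of each general pencil. This span is a $\mathbb P^3$ through a general point, so the curve is plane. By the last paragraph it is a line, and there is only one such line. This is excluded again. So all points of $\Pi\cap\Xi_i$ are fixed, and lemma 2.5 gives $15-5\le5$, a contradiction.

Thus $\Pi$ misses $\Xi_i$. The rank two spinor bundle of the $Q^3$-bundle restricts on $\Pi$ to a limit of twisted tangent bundles. By lemma 2.8(1) it is uniform, with splitting degrees differing by one. So it is itself a twisted tangent bundle [OSS].

It follows that the model $E^i$ over $\mathcal F_j$, which degenerates $C_3/B$, is covered by lines of all three classes. By lemma 2.3 it is adapted to $j$, and $\mathcal X$ is trivial. This completes the proof of theorem 2.2. ∎

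## 3. Remarks

**Example 3.1.** In cases (A), (D), (B) the bundle $\mathcal U^*$ is globally generated. Its nowhere vanishing sections are, respectively, the symplectic forms, the non-isotropic vectors and the non-isotropic spinors.

Let $\mathcal E=\ker(\mathcal U\to\mathcal O/t^u)$, and lift the surjection to $s(t):\mathcal U\to\mathcal O$. Then $s(t)/t^u$ splits the sequence $0\to\mathcal O\to\mathcal E_0\to\ker s\to0$. So $\mathcal E_0^*$ is globally generated. Hence all the $L_i$ are nef on $X^\circ_I$, and $X_I^\circ$ is Fano.

Let $\Sigma$ be the locus where the largest tautological subspace contains $\mathcal O$. When $|J|=1$, the contraction $\varphi_j$, for $j$ the node of $Y$, behaves as follows.

| | codimension $k$ of $\Sigma$ | general fiber | fibers in $\Sigma$ |
|---|---|---|---|
| (A) | $2m-2$ | $\mathbb P^1$ | $\mathbb P^{2m-1}$ |
| (D) | $n-\max J$ | $S_k$ | $S_{k+1}$ |
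| (B) | $3$ | $\mathbb P^2$ | $Q^5$ |

In each case the excess is $k$, so proposition 1.3(3) is sharp. For larger $J$ the same fibers occur inside the fibers of $\varphi_{ij}$, where $i=\max J$. Having a jumping fiber, $X_I^\circ$ is not homogeneous.

**Example 3.2.** We recall the degeneration of [PP] in a form which carries the required $\mathbb P^1$-bundle; compare [Ku] and [Ma, §3.5].

The variety $B_3/P_2$ embeds in $Gr(2,\mathbb O)$, and $B_3/P_{\{2,3\}}$ is its tautological $\mathbb P^1$-bundle. Write an octonion as $tz+u$ with $u$ imaginary. For $t\ne0$ we get the planes $\langle(z_1,u_1),(z_2,u_2)\rangle$ which are isotropic for $t^2z^2+q(u)$ and satisfy
$$u_1\times u_2=t(z_1u_2-z_2u_1).$$
Let $\mathcal Y$ be the closure of this family.

Where $u_1\wedge u_2\ne0$, it is the deformation to the normal cone of the smooth subvariety $G_2/P_2=\{z=0\}$. The remaining points lie in the chart $z_1=1$, $z_2=0$. For isotropic $u_2\neq0$, the map $u_1\mapsto u_1\times u_2$ has a three-dimensional kernel, and its image contains $u_2$. So this chart is a vector bundle of rank three over $Q^5$, on whose fibers $t$ is a nonzero linear form.

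Thus $\mathcal Y$ is smooth over $\Delta$, with special fiber $X^\circ_{\{2\}}$. We let $X^\circ_{\{2,3\}}$ be the tautological $\mathbb P^1$-bundle on this fiber. Both $L_2$ and $L_3$ are globally generated, so it is Fano. The map given by $L_3$ has fiber $Q^5$ over the point $u=0$, so it is not homogeneous.

**Remark 3.3.** The stabilizers of the sections used above are $Sp_{2m}\subset SL_{2m}$, $Spin_{2n-1}\subset Spin_{2n}$ and $G_2\subset Spin_7$. These are Onishchik's inclusions, in which the smaller group is transitive on a flag variety of the larger one. The same three types appear in the classification of nestings in [MOS]. Our proof arrives at them case by case, and a direct explanation would be interesting.

**Remark 3.4.** The Fano assumption cannot be dropped, as the Hirzebruch surfaces show. We use it to extend the contractions and to prevent lines from breaking. Our argument says nothing about limits which are not Fano, or not Kähler.
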